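\documentclass[a4paper,11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{mathptmx}

\newtheorem{theo}{Theorem}[section]
\newtheorem*{theo*}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}

\newcommand{\RM}{\mathbb{R}}
\newcommand{\ZM}{\mathbb{Z}}
\newcommand{\CM}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\ind}{\operatorname{ind}}

\title{The Lagrangian flux conjecture\\ for tori in rational symplectic 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  The Lagrangian $C^0$ flux conjecture predicts that Hamiltonian
  orbits of Lagrangian submanifolds are closed in the Hausdorff
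  topology. We prove it for all Lagrangian tori in $\CP^2$ and in the
  other monotone del Pezzo surfaces, with no assumption on their
  periods. More precisely, a symplectic image of a torus that lies
  close enough to it can be brought back onto it by a local
  Hamiltonian isotopy. As an application, a rational symplectic
  4-manifold satisfies the conjecture for all orientable Lagrangians
  if and only if it is monotone.
\end{abstract}

\noindent\textbf{Keywords:} Lagrangian torus, flux conjecture,
Hamiltonian orbit, monodromy, del Pezzo surface, punctured holomorphic
curve.

\noindent\textbf{Math. Class.:} 53D12, 53D35, 32Q65, 57K43

\section{Introduction}

Let $(M,\omega)$ be a closed symplectic manifold. The flux of a
symplectic isotopy is the cohomology class that records the area swept
out by loops; it vanishes if the isotopy is Hamiltonian. In 2006,
Ono~\cite{ono-flux} proved the flux conjecture: Hamiltonian
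diffeomorphisms form a $C^1$-closed subgroup of the symplectomorphism
group. He then raised the analogous question for the Hamiltonian orbit
of a closed Lagrangian submanifold $L$~\cite{ono-lagrangian}.

Atallah, Chass\'e, Leclercq and Shelukhin~\cite{acls} have more
recently proposed a stronger form of this question, in which no
control on derivatives is assumed. They ask when the following
properties hold.
\begin{itemize}
\item[(A)] $L$ has arbitrarily small neighbourhoods $U$ such that
  every Hamiltonian image of $L$ contained in $U$ is obtained from $L$
  by a Hamiltonian isotopy supported in $U$.
\item[(C)] The Hamiltonian orbit of $L$ is closed, for the Hausdorff
  distance, among the submanifolds that are Lagrangian isotopic to
  $L$.
\end{itemize}
The second one is the \emph{Lagrangian $C^0$ flux conjecture}. The
first is their Speculation~A, stated for a basis of neighbourhoods.

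In dimension at least six, both properties fail for suitable tori in
every symplectic manifold~\cite{chekanov,acls}. In dimension four the
answer depends on $M$. Both hold for a torus whose period group
$\omega(H_2(M,L))$ is discrete~\cite{acls}, but a generic torus does
not have discrete periods. Brendel, Chass\'e and Leclercq~\cite{bcl}
removed this hypothesis for tori in $\CM^2$. On the other hand,
Brendel--Kim~\cite{brendel-kim} and Schmitz~\cite{schmitz} found, in
non-monotone toric surfaces, tori whose Hamiltonian orbit accumulates
on itself.

This leaves open the case of the monotone surfaces, starting with
$\CP^2$. There is a real difference with $\CM^2$, where the fluxes of
loops of Lagrangian tori form a discrete set. For a generic torus in
$\CP^2$ this set is dense~\cite{bcl}, so that areas and Maslov indices
cannot distinguish the torus from some of its arbitrarily close
neighbours. For toric fibres in $\CP^2$, the $C^1$ version of (A)
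follows from their classification by Shelukhin, Tonkonog and
Vianna~\cite[Proposition 7.1]{stv}.

In this paper we treat all tori in all del Pezzo surfaces. We call $M$
\emph{rational} if it is a symplectic $\CP^2$ or $S^2\times S^2$, or a
symplectic blow-up of these, and \emph{monotone} if $[\omega]$ is a
positive multiple of $c_1$. A monotone rational manifold is called a
\emph{del Pezzo surface}. A \emph{symplectic image} of $L$ is its
image under any symplectomorphism of $M$. We prove the following.

\begin{theo*}[Theorem~\ref{theo:main}]
  Let $K$ and $L$ be Lagrangian tori in a del Pezzo surface. Then $K$
  has arbitrarily small neighbourhoods $U$ such that every symplectic
  image of $L$ contained in $U$ is obtained from $K$ by a Hamiltonian
  isotopy supported in $U$.
\end{theo*}

Taking $K=L$ gives (A), and taking for $K$ a limit of images of $L$
gives (C). Monotonicity is exactly the right hypothesis:

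\begin{theo*}[Corollary~\ref{coro:dichotomy}]
  For a rational symplectic 4-manifold $M$ the following are
  equivalent: $M$ is monotone; every Lagrangian torus in $M$ satisfies
  \textup{(A)}; every closed connected orientable Lagrangian surface
  in $M$ satisfies \textup{(C)}.
\end{theo*}

The principle of the proof is to single out a class in $H_1(L)$ which
any symplectomorphism must respect, up to finitely many choices. The
monodromy is then reduced to shears along this class, and the orbits
of shears are discrete. Studying a torus through its nearby parallel
copies goes back to Chekanov~\cite{chekanov}. Constraining the
monodromy by holomorphic discs of least area is the method
of~\cite{stv}. For an arbitrary torus one does not know beforehand
which discs have a non-zero count. We therefore replace the count by a
persistence statement for punctured spheres whose area is less than
half their Maslov index (Proposition~\ref{prop:persist}). The same
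statement rules out the nearby images of $L$ that are not isotopic to
graphs. The counterexamples in the second theorem are easier, and come
from a construction of Chekanov and Schlenk~\cite{chekanov-schlenk}.

\section{Punctured spheres in the complement of a torus}

We first collect what we need about holomorphic curves. The setting is
that of~\cite{cm-lagrangian,dgi}. In this section $M$ is any closed
symplectic 4-manifold and $L\subset M$ is a Lagrangian torus. The
Maslov index $\mu:H_2(M,L)\to\ZM$ is even because $L$ is orientable.

Write $\T^2=\RM^2/\ZM^2$ and $T^*\T^2=\T^2\times\RM^2$, with
coordinates $(q,p)$ and symplectic form $d(p\,dq)$. A \emph{chart} of
$L$ is a symplectic embedding into $M$ of a neighbourhood of the zero
section, sending the zero section onto $L$. Given a Euclidean norm
$|\cdot|$ on the fibre $\RM^2$, choose linear canonical coordinates in
which it is the standard norm, and define the \emph{model structure}
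on $\{p\neq0\}$ by
\[
J\partial_{p_i}=|p|^{-1}\partial_{q_i},\qquad i=1,2.
\]
It is invariant under the dilations $p\mapsto sp$, and it is a
cylindrical almost complex structure on the symplectisation of
$\{|p|=1\}$. The Reeb flow is of Morse--Bott type. Each non-zero class
of $H_1(\T^2)$ contains one circle of closed Reeb orbits, all with the
same period, and there are no other closed orbits.

\begin{defi}
  An almost complex structure $J$ on $M\setminus L$ is
  \textbf{adapted} to $L$ if it is tamed by $\omega$ and agrees near
  $L$ with the model structure, for some chart and some norm. A
  \textbf{$J$-curve} is a non-constant $J$-holomorphic map of finite
  energy from a sphere with $k\geq0$ punctures to $M\setminus L$. It
  is a \textbf{plane} if $k=1$.
\end{defi}

A $J$-curve $u$ compactifies to a surface with boundary on $L$. It has
a class in $H_2(M,L)$, and so an area $\omega(u)>0$, a Maslov index
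$\mu(u)$ and a boundary $\partial u\in H_1(L)$. The boundary of a
plane is non-zero. Every $J$-curve is a branched cover of a simple
$J$-curve, and a plane can only cover a plane.

We shall stretch the neck as follows. Suppose that $J$ is the model
structure on $\{0<|p|\leq r\}$. Let $J^\flat$ agree with $J$ outside
$\{|p|<r/2\}$, and be either a tame structure on the whole of $M$, or
an adapted structure for the same chart and another norm. For
$0<s\leq1$, let $J^\flat_s$ be equal to $J$ outside $\{|p|<sr/2\}$ and
to the push-forward of $J^\flat$ by $p\mapsto sp$ on $\{|p|<sr\}$. It
is a structure of the same kind as $J^\flat$. If it is defined on $M$,
its curves are understood to be closed spheres in $M$.

\begin{theo}[\cite{behwz,cm-compactness}]
  \label{theo:compact}
  Let $J$ be adapted, and let $(J_n)$ be
  \begin{enumerate}
  \item[(a)] a sequence of adapted structures, equal to $J$ on a fixed
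    neighbourhood of $L$ and converging smoothly to $J$; or
  \item[(b)] a sequence $J^\flat_{s_n}$ with $s_n\to0$.
  \end{enumerate}
  Any sequence of $J_n$-curves $u_n$ of bounded area has a subsequence
  that converges to a stable holomorphic building of genus zero. The
  non-constant components of the building in $M\setminus L$ are
  $J$-curves, and for large $n$ their classes add up to the class of
  $u_n$ in $H_2(M,L)$.
\end{theo}

We call these components the \emph{pieces} of the limit. A bound on
the area is enough here because, by Stokes' formula, it bounds the
integral of the contact form over the level sets of $|p|$ in the neck,
and hence the Hofer energy. It follows from case (a) that the
$J$-curves of bounded area represent finitely many classes. The same
is true for a compact family of structures that agree near $L$.

Fix a chart, a norm and $r>0$, and let $\mathcal{J}$ be the
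contractible space of adapted structures that equal the model on
$\{0<|p|\leq r\}$. By the maximum principle no curve is contained in
this region, so the usual transversality results apply within
$\mathcal{J}$. We denote by $Z(u)$ the number of zeros of $du$,
counted with multiplicity.

\begin{theo}[{\cite[Section 3]{dgi}, \cite{wendl,zehmisch}}]
  \label{theo:generic}
  A $J$-curve with $k$ punctures, whose asymptotic orbits are free to
  move, has Fredholm index $\mu+k-2$. Moreover:
  \begin{enumerate}
  \item For generic $J\in\mathcal{J}$, all simple $J$-curves are
    Fredholm regular. It is enough to perturb $J$ in an open set that
    the curves under consideration meet.
  \item For a generic loop $(J_t)_{t\in S^1}$ in $\mathcal{J}$, the
    pairs $(t,u)$, where $u$ is a simple $J_t$-curve of Maslov index
    $\mu$ with $k$ numbered punctures, form a manifold of dimension
    $\mu+k-1$. The subset $\{Z(u)\geq m\}$ is covered by countably
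    many smooth images of manifolds of dimension at most $\mu+k-1-2m$.
  \end{enumerate}
\end{theo}

The last assertion is transversality for jets: a zero of $du$ of order
$\ell$, at an unspecified point, has codimension
$4\ell-2\geq2\ell$. A structure satisfying the conclusion of point 1
will be called \emph{regular}.

The positions of the asymptotic orbits in their circles define a point
$\ev(u)\in\T^k$. The next lemma is specific to dimension four.

\begin{lemm}
  \label{lemm:automatic}
  The map $(t,u)\mapsto(t,\ev(u))$ is a submersion at every simple
  curve with $Z(u)<\mu(u)/2$.
\end{lemm}
\begin{proof}
  It suffices to show that $u$ is regular for the problem in which $t$
  and all the asymptotic orbits are fixed. This problem has index
  $\ind=\mu-2$. Wendl's criterion~\cite[Theorem 1]{wendl} says that a
  curve of genus zero is regular as soon as
  \[
  \ind>c_N+Z(u),\qquad\text{where}\quad 2c_N=\ind-2+\#\Gamma_0
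  \]
  and $\Gamma_0$ is the set of punctures of even Conley--Zehnder
  index. In the translation-invariant trivialisation this index is $0$
  at a free negative end and $1$ at a fixed one. Thus $\Gamma_0$ is
  empty, $c_N=\mu/2-2$, and the criterion reads $Z(u)<\mu/2$.
\end{proof}

We also recall the basic observation of Cieliebak and
Mohnke~\cite{cm-lagrangian}.

\begin{lemm}
  \label{lemm:planes}
  In case (b) of Theorem~\ref{theo:compact}, suppose that $J^\flat$ is
  defined on $M$ and that the spheres $u_n$ pass through a fixed point
  of $L$. Then at least two pieces of the limit are planes.
\end{lemm}
\begin{proof}
  The limit has a non-constant component in $T^*L$. This component has
  a puncture, since $T^*L$ is exact. The components that can be
  reached from it by crossing punctures (and not nodes) form a tree
  with at least two leaves, and each leaf has exactly one puncture. No
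  Reeb orbit is contractible in $T^*L$, so a leaf lies neither in
  $T^*L$ nor in the symplectisation.
\end{proof}

\section{Short curves}

From now on, until Section~\ref{sec:thin}, $M$ is a del Pezzo surface,
scaled so that $[\omega]=c_1$. Our aim in this section is to find
curves that cannot be removed by changing the almost complex
structure.

The homomorphism $\omega-\mu/2$ on $H_2(M,L)$ vanishes on the image of
$H_2(M)$. Since $M$ is simply connected, there is a unique class
$\lambda_L\in H^1(L;\RM)$ such that
\begin{equation}
  \label{equ:lambda}
  \omega(\beta)-\tfrac12\mu(\beta)=\lambda_L(\partial\beta)
  \qquad\text{for all }\beta\in H_2(M,L).
\end{equation}
This class is natural under symplectomorphisms of $M$.

\begin{defi}
  A $J$-curve $u$ is \textbf{short} if $\omega(u)<\mu(u)/2$, that is,
  if $\lambda_L(\partial u)<0$.
\end{defi}

A short curve has $\mu(u)\geq2$ and $\partial u\neq0$. Since the
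condition is linear in the class, the simple curve underlying a short
curve is short. For the same reason, a limit of short curves has at
least one short piece.

\begin{prop}
  \label{prop:exist}
  If $\lambda_L:H_1(L;\ZM)\to\RM$ is injective, then every adapted
  structure has a short curve.
\end{prop}
\begin{proof}
  Rational manifolds are uniruled~\cite{gromov,mcduff}: there is a
  constant $C$ such that, for every tame structure on $M$, each point
  lies on a non-constant holomorphic sphere of area at most $C$. Apply
  this to the structures $J^\flat_s$ and to a point of $L$, and let
  $s\to0$. The boundaries of the pieces of the limit add up to zero.
  By Lemma~\ref{lemm:planes} one of them is non-zero, so $\lambda_L$
  does not vanish on it. Hence $\lambda_L$ is negative on the boundary
  of some piece.
\end{proof}

\begin{prop}
  \label{prop:persist}
  Suppose that some adapted structure $J$ has a simple, Fredholm
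  regular, short curve in a class $\beta$. Then every adapted
  structure $J'$ has a short curve that either is in the class $\beta$
  or has area less than $\omega(\beta)$.
\end{prop}
\begin{proof}
  Call an adapted structure \emph{good} if it satisfies the
  conclusion. We proceed in several steps.

  \paragraph{1.---}
  A limit of good structures, of type (a) or (b) in
  Theorem~\ref{theo:compact}, is good. Indeed, after passing to a
  subsequence, the given short curves converge and have a common class
  $\beta'$, with $\beta'=\beta$ or $\omega(\beta')<\omega(\beta)$. The
  limit has a short piece. If this is the only piece, it is in the
  class $\beta'$. Otherwise its area is less than $\omega(\beta')$.

  \paragraph{2.---}
  In steps 2 to 4 we assume that $J$ and $J'$ have the same chart and
  norm, so that they lie in one space $\mathcal{J}$. Take a loop in
  $\mathcal{J}$ through $J$ and $J'$, and perturb it to a generic loop
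  $(J_t)$. By regularity of the given curve, some $J_t$ has a curve in
  the class $\beta$ if the perturbation is small enough. We shall show
  that every $J_t$ is good. Since the perturbation is arbitrarily
  small, step 1 will imply that $J'$ is good.

  Among the classes of all short $J_t$-curves, $t\in S^1$, choose a
  class $\gamma$ of least area, taking $\gamma=\beta$ if $\beta$ is
  such a class. All $J_t$-curves in the class $\gamma$ are simple, by
  minimality. Let $k\geq1$ be the least number of punctures of these
  curves. Let $\mathcal{M}$ be the space of pairs $(t,u)$, where $u$
  is a $J_t$-curve in the class $\gamma$ with $k$ numbered punctures.
  It is a non-empty manifold of dimension $\mu+k-1$, where
  $\mu=\mu(\gamma)\geq2$.

  \paragraph{3.---}
  We claim that $\mathcal{M}$ is compact. The limit of a sequence in
  $\mathcal{M}$ has a short piece $u$, whose area is at least
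  $\omega(\gamma)$. So $u$ is the only piece, and it is in the class
  $\gamma$. As the building is stable and of genus zero, there are no
  constant components in $M\setminus L$ either.

  The rest of the building lies in symplectisation levels. Each of its
  connected components is attached to $u$ along exactly one orbit,
  since the genus is zero. Each also carries at least one of the $k$
  negative ends of the building, since Reeb orbits are not homologous
  to zero. Thus $u$ has at most $k$ punctures, and by the choice of
  $k$ it has exactly $k$. Each of these connected components therefore
  has one positive and one negative end. The two orbits are
  homologous, so they have the same period, and the component consists
  of branched covers of trivial cylinders. Having genus zero and two
  ends, it consists of trivial cylinders only. By stability there are
  no symplectisation levels, and the limit belongs to $\mathcal{M}$.

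  \paragraph{4.---}
  Replace $\mathcal{M}$ by one of its connected components, and
  consider
  \[
  \Phi:\mathcal{M}\to S^1\times\T^k,\qquad \Phi(t,u)=(t,\ev(u)).
  \]
  Let $\Sigma$ be the compact set of points where $\Phi$ is not a
  submersion. By Lemma~\ref{lemm:automatic} it lies in
  $\{Z\geq\mu/2\}$. By Theorem~\ref{theo:generic} it has Hausdorff
  dimension at most
  \[
  (\mu+k-1)-\mu=k-1.
  \]
  In particular $\Sigma\neq\mathcal{M}$. Moreover $\Phi(\Sigma)$ has
  codimension at least two in $S^1\times\T^k$, so its complement $O$
  is open, dense and connected. The set $\Phi(\mathcal{M})\cap O$ is
  closed in $O$ by step 3, and it is open by the definition of
  $\Sigma$. It is non-empty because
  $\Phi(\mathcal{M}\setminus\Sigma)$ is open and non-empty. Hence the
  compact set $\Phi(\mathcal{M})$ contains $O$, and $\Phi$ is
  surjective. Every $J_t$ thus has a curve in the class $\gamma$, and
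  is good.

  \paragraph{5.---}
  Suppose next that $J'$ has the same chart as $J$ but another norm.
  Modify $J'$ near $L$ to obtain a structure $J^\flat$ with the norm
  of $J$. All the $J^\flat_s$ are good by the previous steps, so $J'$
  is good by step 1.

  \paragraph{6.---}
  Finally let $\iota$ and $\iota'$ be the charts of $J$ and $J'$. The
  germ $\iota^{-1}\iota'$ has the form $(Q(q,p),P(q,p))$ with
  $P(q,0)=0$. The symplectic germs $(Q(q,sp),s^{-1}P(q,sp))$,
  $s\in[0,1]$, join it to the cotangent lift of a diffeomorphism of
  $\T^2$. This diffeomorphism is isotopic to an element of
  $GL(2,\ZM)$, whose cotangent lift we denote by $A$. So there is a
  path of charts of $L$ from $\iota'$ to $\iota\circ A$.

  The symplectic vector field generating this path is tangent to $L$.
  It is therefore Hamiltonian near $L$, and can be cut off. We obtain
  a Hamiltonian isotopy of $M$ that preserves $L$, hence acts
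  trivially on $H_2(M,L)$. It carries $J'$ to a structure adapted for
  the chart $\iota$, because $A$ only changes the norm. Step 5
  concludes the proof.
\end{proof}

\begin{rema}
  It matters that curves with several punctures are allowed. A plane
  can degenerate to a building in which the only short piece is not a
  plane, and step 3 would then fail.
\end{rema}

\section{Nearby images of a torus}

Let $K$ and $L$ be Lagrangian tori in $M$. We fix a chart of $K$ and
use it to regard $\T^2\times\Omega$ as a subset of $M$ when
$\Omega\subset\RM^2$ is close to the origin. We write
$K_x=\T^2\times\{x\}$. There are two kinds of symplectic images of $L$
to be excluded near $K$: those that are compressible in the chart, and
the parallel tori $K_x$ with $x\neq0$.

\subsection{Compressible tori}

\begin{prop}
  \label{prop:incompressible}
  There is a neighbourhood $\Omega$ of $0$ such that, for every
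  symplectic image $L'\subset\T^2\times\Omega$ of $L$, the map
  $H_1(L')\to H_1(\T^2)=\ZM^2$ is injective.
\end{prop}
\begin{proof}
  Fix a structure $J_L$ adapted to $L$, and choose
  $\epsilon\in(0,1)$ less than the area of every $J_L$-curve. Consider
  the two triples $(\nu_1,\nu_2,\nu_3)$ given by
  \[
  \big((1,0),(0,1),(-1,-1)\big)\qquad\text{and}\qquad
  \big((1,2),(1,3),(-2,-5)\big).
  \]
  In each of them $(\nu_1,\nu_2)$ is a basis of $\ZM^2$ and
  $\nu_1+\nu_2+\nu_3=0$. Each defines a triangle
  \[
  \Delta=\{p:\ \langle p,\nu_i\rangle>-\epsilon/3,\ i=1,2,3\}.
  \]
  The manifold $\T^2\times\Delta$ is the complement of the three
  coordinate lines $D_1,D_2,D_3$ in a projective plane $X$ whose lines
  have area $\epsilon$. Up to a common sign, the meridian of $D_i$ has
  class $\nu_i$. We decrease $\epsilon$ so that both triangles lie in
  the chart, and take for $\Omega$ their intersection.

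  Let $L'=\phi(L)\subset\T^2\times\Omega$, and suppose that the image
  of $H_1(L')$ lies in a line $\ell\subset\RM^2$. No vector of the
  first triple is parallel to a vector of the second. Hence one of the
  triples has no vector in $\ell$. We use this triple, and regard $L'$
  as a torus in the corresponding $X$.

  Let $J$ be a structure on $X\setminus L'$ that is adapted to $L'$
  and standard near the $D_i$. Perturbing it away from $L'$ and the
  $D_i$, we may assume that all simple curves with at least one
  puncture are regular. By Gromov's theorem~\cite{gromov}, each
  $J^\flat_s$ has a sphere of degree one through a given point of
  $L'$. Let $s\to0$. The pieces of the limit have total area
  $\epsilon$, and at least two of them are planes by
  Lemma~\ref{lemm:planes}. Each piece thus has area less than
  $\epsilon$. In particular no piece is closed, and none is contained
  in a line $D_i$.

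  The intersection numbers of the pieces with $D_i$ are non-negative
  and add up to $1$. A piece with intersection numbers
  $(n_1,n_2,n_3)\in\{0,1\}^3$ has a boundary whose image in $\ZM^2$ is
  $\pm\sum n_i\nu_i$. If the $n_i$ are not all equal, this vector is
  $\pm\nu_j$ for some $j$, which is not in $\ell$. So a single piece
  meets all three lines, and the others meet none of them.

  Consequently $\T^2\times\Delta$ contains a plane of area less than
  $\epsilon$. Let $u$ be the underlying simple plane. It is regular,
  so its index $\mu(u)-1$ is non-negative, and $\mu(u)\geq2$ by
  parity. Its closure is compact in $\T^2\times\Delta$. We can
  therefore find an adapted structure on $M\setminus L'$ that agrees
  with $J$ near $L'$ and near the image of $u$. Seen in $M$, the plane
  $u$ is still regular and has the same area and Maslov index. It is
  short, since $\omega(u)<1\leq\mu(u)/2$.

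  By Proposition~\ref{prop:persist}, the structure $\phi_*J_L$ has a
  curve of area less than $\epsilon$. This contradicts the choice of
  $\epsilon$.
\end{proof}

\subsection{Parallel tori}

Translating $K$ to $K_x$ preserves Maslov indices, and adds
$\langle x,v\rangle$ to the area of a class with boundary $v$. Hence
$\lambda_{K_x}=\lambda_K+x$. If a symplectomorphism $\phi$ sends $L$
to $K_x$, and $h:H_1(L)\to\ZM^2$ is the induced isomorphism, we obtain
\begin{equation}
  \label{equ:flux}
  \lambda_K+x=\lambda_L\circ h^{-1}.
\end{equation}

\begin{prop}
  \label{prop:discrete}
  In some neighbourhood of $0$ there are only finitely many $x$ for
  which $K_x$ is a symplectic image of $L$.
\end{prop}
\begin{proof}
  If $\lambda_L$ is not injective on $H_1(L;\ZM)$, its values lie in a
  cyclic group $c\ZM$. Then $\lambda_K+x\in c\ZM^2$
  by~\eqref{equ:flux}, and we are done. So assume that $\lambda_L$ is
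  injective.

  \paragraph{1.---}
  Let $J$ be a regular structure adapted to $L$. By
  Proposition~\ref{prop:exist} it has a short curve. Let $\beta$ be
  the class of a short curve of least area, and put $a=\omega(\beta)$
  and $v=\partial\beta\neq0$. This curve is simple, hence regular.

  \paragraph{2.---}
  Let $I$ be a regular structure adapted to $K$. Choose a cut-off
  function $\chi(p)$, equal to $1$ near $0$ and supported in the
  chart, and let $\psi_x$ be the time-one map of the vector field
  $\chi(p)\,x\cdot\partial_p$. For small $x$ it is the translation by
  $x$ on a fixed neighbourhood of $K$. The form
  $\psi_x^*\omega-\omega$ is thus supported in a fixed compact subset
  of $M\setminus K$, and it tends to zero with $x$. For $x$ in a
  neighbourhood of $0$ we therefore have
  \[
  \psi_x^*\omega(\xi,I\xi)\geq\tfrac12\,\omega(\xi,I\xi)
  \qquad\text{for all }\xi\in T(M\setminus K).
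  \]
  For such $x$, the structure $I_x=(\psi_x)_*I$ is regular and adapted
  to $K_x$. Every $I_x$-curve of area at most $a$ is the image of an
  $I$-curve of area at most $2a$. Its boundary thus belongs to a
  finite set $V\subset\ZM^2$ that does not depend on $x$.

  \paragraph{3.---}
  Suppose that $\phi(L)=K_x$. The structure $I_x$ has no short curve
  of area less than $a$. Otherwise it would have a simple one, and
  Proposition~\ref{prop:persist} would give a short $\phi_*J$-curve of
  area less than $a$. Now apply Proposition~\ref{prop:persist} in the
  other direction, starting from $\phi_*J$. It yields an $I_x$-curve
  in the class $\phi_*\beta$. Hence $h(v)\in V$.

  \paragraph{4.---}
  Choose a basis $(e_1,e_2)$ of $H_1(L)$ such that $v$ is a multiple
  of $e_1$. For each value in $V$ that occurs, fix one isomorphism
  $h_0$ sending $v$ to it. If $h(v)=h_0(v)$, then
  \[
  h^{-1}h_0=\begin{pmatrix}1&m\\0&\pm1\end{pmatrix}
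  \qquad\text{for some }m\in\ZM.
  \]
  By~\eqref{equ:flux}, the values of $\lambda_K+x$ on the basis
  $(h_0e_1,h_0e_2)$ are
  \[
  \lambda_L(e_1)\qquad\text{and}\qquad
  m\lambda_L(e_1)\pm\lambda_L(e_2).
  \]
  So $x$ lies in a finite union of arithmetic progressions, and such a
  set has finitely many points in any bounded region.
\end{proof}

\subsection{Hamiltonian orbits}

The last ingredient is Dimitroglou Rizell's refinement of the nearby
Lagrangian theorem for $\T^2$, which was proved in~\cite{dgi}. Recall
that a Lagrangian is weakly exact if every disc with boundary on it
has zero area.

\begin{theo}[{\cite[Theorem B]{rizell}}]
  \label{theo:nearby}
  Let $\Omega\subset\RM^2$ be open and convex. A weakly exact
  Lagrangian torus in $\T^2\times\Omega$ is carried to the graph of a
  closed one-form by a Hamiltonian isotopy supported in
  $\T^2\times\Omega$.
\end{theo}

\begin{theo}
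  \label{theo:main}
  Let $K$ and $L$ be Lagrangian tori in a del Pezzo surface, and fix a
  chart of $K$. For every sufficiently small convex open neighbourhood
  $\Omega$ of $0$, each symplectic image of $L$ contained in
  $\T^2\times\Omega$ is carried to $K$ by a Hamiltonian isotopy
  supported in $\T^2\times\Omega$.
\end{theo}
\begin{proof}
  Take $\Omega$ inside the neighbourhood of
  Proposition~\ref{prop:incompressible}. By
  Proposition~\ref{prop:discrete} we may also assume that no $K_x$
  with $x\in\Omega\setminus\{0\}$ is a symplectic image of $L$.

  Let $L'\subset\T^2\times\Omega$ be a symplectic image of $L$. Its
  fundamental group injects into that of $\T^2\times\Omega$. Hence
  $\pi_2(\T^2\times\Omega,L')=0$, and $L'$ is weakly exact there.
  Theorem~\ref{theo:nearby} carries it to the graph of a form $x+df$
  with $x$ constant. The mean value $x$ of this form belongs to
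  $\Omega$ by convexity. The graphs of $x+t\,df$, $t\in[0,1]$,
  therefore stay in $\T^2\times\Omega$, and they give a Hamiltonian
  isotopy to $K_x$ supported there. Then $K_x$ is a symplectic image
  of $L$, so $x=0$.
\end{proof}

We list some direct consequences.

\begin{coro}
  \label{coro:closed}
  Every Lagrangian torus $L$ in a del Pezzo surface satisfies
  \textup{(A)}. Its orbits under Hamiltonian diffeomorphisms and under
  symplectomorphisms are Hausdorff-closed among all Lagrangian tori.
  In particular $L$ satisfies \textup{(C)}.
\end{coro}
\begin{proof}
  For (A), take $K=L$ in the theorem. If symplectic images $L_n$ of
  $L$ converge to a Lagrangian torus $K$, they eventually lie in
  $\T^2\times\Omega$, and are then Hamiltonian isotopic to $K$.
\end{proof}

\begin{coro}
  \label{coro:packing}
  In a del Pezzo surface, a sequence of pairwise disjoint symplectic
  images of a Lagrangian torus cannot converge to a Lagrangian torus
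  in the Hausdorff distance.
\end{coro}
\begin{proof}
  Far enough along the sequence, all the tori would be Hamiltonian
  isotopic to the zero section inside a chart of the limit. Any two
  such tori intersect~\cite{gromov}.
\end{proof}

\begin{coro}
  Let $F:M\to\RM^2$ be a completely integrable system on a del Pezzo
  surface. Over a compact set of regular values, only finitely many
  Liouville tori are symplectic images of a given torus.
\end{coro}
\begin{proof}
  Action-angle coordinates are charts in which the Liouville tori are
  the $K_x$. Apply Proposition~\ref{prop:discrete} and compactness.
\end{proof}

\section{Examples}

\subsection{Toric fibres in $\CP^2$}

Give the lines area $3$. Let $L(a,b,c)$, with $a+b+c=3$, be the toric
fibre whose three standard discs of Maslov index two have areas $a$,
$b$ and $c$. In the basis formed by the boundaries of the first two
discs, $\lambda_L=(a-1,b-1)$.

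When these two numbers are rationally independent, the orbit of
$\lambda_L$ under the monodromies of Lagrangian loops is
dense~\cite[Proposition 5.14]{bcl}. Equation~\eqref{equ:flux} alone
then cannot give Proposition~\ref{prop:discrete}. The disc of least
area has area less than $1$, and it plays the role of the short curve;
this is how these fibres are distinguished in~\cite{stv}.

The fibres $L(a,b,c)$ and $L(b,a,c)$ are Hamiltonian isotopic, and
they are disjoint but very close when $a-b$ is small and non-zero. So
the size of the neighbourhood in (A) cannot be chosen locally
uniformly in the torus.

\subsection{Thin tori in non-monotone manifolds}
\label{sec:thin}

We now drop the monotonicity assumption. Chekanov and
Schlenk~\cite[Theorem 1.5]{chekanov-schlenk} showed that dragging a
thin torus over a sphere shifts one of its periods. It was observed
in~\cite{acls,bcl} that this can be used to make orbits accumulate. We
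give the argument in the form that we need.

\begin{prop}
  \label{prop:thin}
  Let $M$ be a closed simply connected symplectic 4-manifold in which
  $[\omega]$ and $c_1$ are linearly independent. Then $M$ contains a
  Lagrangian torus that does not satisfy \textup{(A)}, and whose
  Hamiltonian orbit is not $C^\infty$-closed in its Lagrangian isotopy
  class.
\end{prop}
\begin{proof}
  Choose $S_1,S_2\in\pi_2(M)=H_2(M)$ with $c_1(S_1)=0$,
  $\omega(S_1)\neq0$ and $c_1(S_2)\neq0$. We use the model
  $N=\RM/\ZM\times\RM\times\CM$, with coordinates $(\theta,y,z)$ and
  symplectic form
  $d\big(y\,d\theta+\tfrac12\operatorname{Im}\bar z\,dz\big)$.

  \paragraph{1.---}
  Fix an embedded loop $\gamma$ in $M$. For $i=1,2$, choose loops
  $\gamma^i_t$, $t\in[0,1]$, that start and end at $\gamma$, agree
  with $\gamma$ on a fixed arc, and sweep out a torus in the class
  $S_i$. By general position in dimension four, we may assume that all
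  these loops are embedded. Let $f_i(t)$ be the area swept out up to
  time $t$, so that $f_i(1)=\omega(S_i)$. Put
  $C=1+\max_{i,t}|f_i(t)|$.

  Near an interior point of the fixed arc, choose Darboux coordinates
  $(\theta,y,z)$ in which every $\gamma^i_t$ is the $\theta$-axis. For
  $s\in[1,1+4C]$, replace this axis by the curve
  \[
  y=0,\qquad z=\sqrt{s}\,\chi(\theta)e^{2\pi\sqrt{-1}\,m\theta},
  \]
  where $\chi$ is a bump function with $\pi m\int\chi^2=1$. For large
  $m$ we can take $\chi$ so small that the curve stays in the chart.
  This gives embedded loops $\gamma^i_{t,s}$, and
  $\gamma^i_{0,s}=\gamma^i_{1,s}$ is a loop $\gamma_s$ that does not
  depend on $i$. The area swept out along a path in the $(t,s)$
  rectangle is the variation of $s+f_i(t)$.

  \paragraph{2.---}
  Call \emph{tube} a symplectic embedding into $M$ of a neighbourhood
  of $\{y=z=0\}\subset N$. By the isotropic neighbourhood theorem with
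  parameters, a compact family of embedded loops with trivialised
  symplectic normal bundles extends to a family of tubes, uniquely up
  to homotopy. Choose tubes $e_s$ around the $\gamma_s$. The
  symplectomorphism
  \[
  \rho(\theta,y,z)=\big(\theta,\ y-\pi|z|^2,\
  e^{2\pi\sqrt{-1}\,\theta}z\big)
  \]
  changes the trivialisation by one twist. Over the torus swept out by
  $\gamma^i_t$, the symplectic normal bundle has degree $c_1(S_i)$.
  Hence there are tubes $e^i_{t,s}$ around the $\gamma^i_{t,s}$, of
  uniform size, such that
  \[
  e^i_{0,s}=e_s,\qquad e^i_{1,s}=e_s\circ\rho^{k_i},\qquad
  |k_i|=|c_1(S_i)|.
  \]

  \paragraph{3.---}
  For small $a>0$ and small $y$, let
  $\tau_y=\RM/\ZM\times\{y\}\times\{\pi|z|^2=a\}$, and put
  $L_s=e_s(\tau_0)$. The family of Lagrangian tori
  $e^i_{t,s}(\tau_y)$ has zero flux on the $z$-circle. Its flux on the
  $\theta$-circle is the variation of $s+f_i(t)+y$. Along a path where
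  this quantity is constant, the isotopy is exact and thus
  Hamiltonian. Writing $\sim$ for Hamiltonian isotopy, we find for
  $s\in[1+C,1+3C]$ that
  \[
  L_s\sim e^i_{1,s-\omega(S_i)}(\tau_0)
  =e_{s-\omega(S_i)}(\tau_{-k_ia})\sim L_{s-\sigma_i},
  \qquad\sigma_i=\omega(S_i)+k_ia.
  \]
  Since $k_1=0$ and $k_2\neq0$, we can choose $a$ so that
  $\sigma_2/\sigma_1$ is irrational and $|\sigma_i|\leq C$.

  Take a half-open interval $E\subset[1+C,1+3C]$ of length
  $|\sigma_1|+|\sigma_2|$. The map that adds $|\sigma_1|$ or subtracts
  $|\sigma_2|$, whichever stays in $E$, is an irrational rotation. So,
  for $s_0\in E$, the set $\{s\in E: L_s\sim L_{s_0}\}$ is dense in
  $E$. It is also countable: $L_s$ bounds a chain of area
  $s+\textup{const}$, and for $s$ in this set that number lies in the
  countable group $\omega(H_2(M,L_{s_0}))$. The orbit of $L_{s_0}$ is
  therefore not closed. Finally, for $s\neq s_0$ close to $s_0$, the
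  torus $L_s$ is the graph of a non-exact form in a chart of
  $L_{s_0}$. Hence (A) fails too.
\end{proof}

\begin{coro}
  \label{coro:dichotomy}
  For a rational symplectic 4-manifold $M$ the following are
  equivalent:
  \begin{enumerate}
  \item $M$ is monotone;
  \item every Lagrangian torus in $M$ satisfies \textup{(A)};
  \item every closed connected orientable Lagrangian surface in $M$
    satisfies \textup{(C)};
  \item the Hamiltonian orbit of every Lagrangian torus in $M$ is
    $C^\infty$-closed.
  \end{enumerate}
\end{coro}
\begin{proof}
  Suppose that $M$ is monotone. Corollary~\ref{coro:closed} gives 2,
  4, and the case of tori in 3. An orientable Lagrangian surface of
  genus $g$ has self-intersection $2g-2$ and is orthogonal to
  $[\omega]$. Since $b_2^+(M)=1$, this forces $g\leq1$. For spheres,
  (C) is proved in~\cite{acls}.

  Suppose that $M$ is not monotone. It contains a symplectic sphere of
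  non-negative self-intersection, on which $\omega$ and $c_1$ are both
  positive. These two classes are therefore linearly independent, and
  Proposition~\ref{prop:thin} shows that 2, 3 and 4 all fail.
\end{proof}

\section{Final remarks}

The failure of the flux conjecture is closely related to that of
Lagrangian Poincar\'e recurrence, which asks whether some iterate of a
Hamiltonian diffeomorphism must move $L$ to a submanifold that meets
$L$. In the counterexamples of
Bro\'ci\'c--Shelukhin~\cite{brocic-shelukhin} and of
Schmitz~\cite{schmitz}, the iterated images accumulate on Lagrangian
tori. Corollary~\ref{coro:packing} shows that this cannot happen in a
del Pezzo surface. It does not prove recurrence there, because
disjoint images might still converge to a set that is not a Lagrangian
torus.

We have not considered non-orientable Lagrangians. Nor have we
determined which tori of a non-monotone rational manifold satisfy (A)
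and (C). Monotonicity is what makes the definition of a short curve
work: through~\eqref{equ:lambda}, one linear inequality forces both a
positive Maslov index and a non-zero boundary. Without it, a small
exceptional sphere could be the short curve of least area, and it
would carry no information about the torus.

\end{document}
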